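\documentclass[12pt,oneside]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\trdeg}{tr.deg}
\DeclareMathOperator{\rank}{rank}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
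\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}

\title{Exponential Algebraic Closedness\\ for fibrewise rotund varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A$ be a complex abelian variety of dimension $n$. The Exponential Algebraic Closedness conjecture predicts that every free and rotund subvariety $V$ of $\C^n\times A$ meets the graph of the exponential map. Aslanyan, Kirby and Mantova proved this when $V$ projects dominantly to $\C^n$.

We allow the projection $X$ of $V$ to have any dimension, and assume only that the product of $X$ with a general fibre is rotund. This proves the conjecture for all simple abelian varieties, and for all products $X\times W$ when $A$ is arbitrary. With a further density argument we prove it whenever $\dim X\leq 2$, and hence for all abelian varieties of dimension at most three.
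\end{abstract}

\noindent{\small\textbf{\textit{Keywords.}} Exponential Algebraic Closedness, abelian varieties, valuations, o-minimality.}

\noindent{\small\textbf{\textit{2020 MSC.}} Primary: 14K20, 11G10; Secondary: 03C64, 12J20, 32H30.}

\tableofcontents

\section{Introduction}

Zilber's work on the model theory of exponentiation \cite{Zil05} led to the expectation that a system of polynomial and exponential equations is solvable unless it is overdetermined, possibly after passing to a quotient group, or conflicts with the functional equation. The precise statement is the \emph{Exponential Algebraic Closedness} (EAC) conjecture. It makes sense for every semiabelian variety, and Bays and Kirby \cite{BK18} showed that it has quasiminimality as a consequence. This paper concerns the abelian case.

Let $A$ be a complex abelian variety of dimension $n$, with Lie algebra $\fa=\C^n$, exponential map $\exp:\fa\to A$ and period lattice $\Lambda$. Subvarieties are closed and irreducible, and are identified with their complex points. Given an abelian subvariety $B$ with Lie algebra $\fb$, and a subvariety $Y$ of $\fa$, $A$ or $\fa\times A$, we write $Y_B$ for the Zariski closure of the image of $Y$ in $\fa/\fb$, $A/B$ or $\fa/\fb\times A/B$.

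A subvariety $V\subseteq\fa\times A$ is \emph{rotund} if $\dim V_B\geq\dim A/B$ for all $B$. It is \emph{free} if the maps $V\to\fa/\fb$ and $V\to A/B$ are non-constant for all $B\neq A$. A point $(x,\exp x)\in V$ is called an \emph{exponential point}.

\begin{conjecture}[EAC for abelian varieties]\label{conj}
Every free and rotund subvariety of $\fa\times A$ has an exponential point.
\end{conjecture}

Throughout, $X$ denotes the projection of $V$ to $\fa$, which is closed because $A$ is complete, and $V_x\subseteq A$ denotes the fibre over $x\in X$. Our starting point is the following result of Aslanyan, Kirby and Mantova.

\begin{theorem}[\cite{AKM23}]\label{thm:AKM}
If $X=\fa$, then $V$ has an exponential point.
\end{theorem}

Let $W$ be an irreducible component of a general fibre $V_x$. We say that $V$ is \emph{fibrewise rotund} if $X\times W$ is rotund, that is, if
\begin{equation}\label{eq:fibrewise}
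\dim X_B+\dim W_B\geq\dim A/B\quad\text{for every abelian subvariety }B\subseteq A.
\end{equation}
This does not depend on the choice of $W$ (see Section~\ref{sec:tangent}), and it implies that $V$ is rotund. It holds trivially when $X=\fa$, so our main theorem contains Theorem~\ref{thm:AKM}.

\begin{theorem}\label{thm:main}
Let $A$ be a complex abelian variety and let $V\subseteq\fa\times A$ be fibrewise rotund. Then $V$ has an exponential point. Moreover, the set of $x$ with $(x,\exp x)\in V$ is Zariski dense in $X$.
\end{theorem}

No freeness assumption is needed. If $A$ is simple, then \eqref{eq:fibrewise} just says that $\dim V\geq n$, and we obtain the whole conjecture.

\begin{corollary}\label{cor:simple}
If $A$ is simple, then every subvariety of $\fa\times A$ of dimension at least $n$ has an exponential point. In particular, Conjecture~\ref{conj} holds for $A$.
\end{corollary}

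For products, the two notions of rotundity agree.

\begin{corollary}\label{cor:split}
Let $A$ be any complex abelian variety, and let $X\subseteq\fa$ and $W\subseteq A$ be subvarieties. Then $\exp(X)$ meets every translate of $W$ if and only if $X\times W$ is rotund.
\end{corollary}

The `only if' part is clear: if \eqref{eq:fibrewise} fails for $B$, then $W-\exp(X)$ has null image in $A/B$. We also reach some varieties which are not fibrewise rotund.

\begin{theorem}\label{thm:small}
Conjecture~\ref{conj} holds whenever $\dim X\leq2$. Consequently, it holds for every abelian variety of dimension at most $3$.
\end{theorem}

Conjecture~\ref{conj} in full is not proved here; Section~\ref{sec:final} says what is left.

Apart from \cite{AKM23}, the closest earlier work is that of Gallinaro \cite{Gal21,Gal22}, who treated products $X\times W$ with $X$ \emph{linear}. Products in which $W$ is a divisor are accessible to value distribution theory; see Noguchi \cite[Theorem~4.2]{Nog17}. For algebraic tori, the cases where $X$ is the whole space, a linear space or a curve are due to Brownawell and Masser \cite{BM17}, Gallinaro \cite{Gal23}, and Mantova and Masser \cite{MM24} respectively. To our knowledge, Conjecture~\ref{conj} was not known for simple abelian varieties, for general products, or in dimension three.

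As in \cite{Kir19,Gal21}, we consider the map $\delta(x,w)=w-\exp x$ on $V$. On a large region of $V$, the average number of solutions of $\delta=a$ is a volume, and it is large. To pass from the average to $a=0$, we move $a$ along a segment and bound the number of solutions which escape from the region, in the spirit of Ahlfors' theory of covering surfaces. The difficulty is that the coordinates of a point of $X$ grow at different rates, so for a badly chosen region all the solutions may escape. Most of the paper is devoted to finding a region of the right shape. We get it from a valuation on the function field of $X$ which minimises a certain defect.

\paragraph{Overview of the paper.}
Section~\ref{sec:example} illustrates the choice of region. Section~\ref{sec:tangent} uses Ax's theorem to describe the tangent spaces of $W$ in terms of finitely many abelian subvarieties. The region is constructed in Section~\ref{sec:boxes}, and Theorem~\ref{thm:main} is proved, in a quantitative form, in Section~\ref{sec:count}. Section~\ref{sec:small} proves Theorem~\ref{thm:small}, and Section~\ref{sec:final} discusses the limits of the method.

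\section{An example}\label{sec:example}

This section is only motivation. Let $\wp$ be the Weierstrass function of an elliptic curve $E$, with values in the Riemann sphere, and consider
\[
\wp(x_1)=\wp(x_2^3)+1,\qquad \wp(x_2)=x_1.
\]
Here $A=E^3$ and $X$ is the surface $x_3=x_2^3$. On $W$ the coordinate $w_2$ is constant, while $(w_1,w_3)$ runs over a curve which is not a coset. One checks that \eqref{eq:fibrewise} holds.

Suppose we look for solutions with $|x_1|,|x_2|\leq R$. Translating the second equation by an element of $E$ moves $x_2$ by about $1$, and hence $x_3$ by about $R^2$. To keep the first equation satisfied, $x_1$ may also have to travel a distance of about $R^2$, which takes it out of the region.

Instead, put
\[
x_2=Rs_2,\qquad (x_1,x_3)=R^3(s_1,s_2^3),
\]
with $(s_1,s_2)$ in a fixed cube. There are now about $R^8$ solutions on average, and the argument of Section~\ref{sec:count} shows that only $O(R^7)$ of them can cross the boundary during a translation. Two features make this work. The fast coordinates $x_1,x_3$ span the Lie algebra of an abelian subvariety, and after dividing each coordinate by its scale, $X$ is still transverse to the tangent spaces of $W$. We shall show that both can always be arranged.

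\section{Tangent spaces}\label{sec:tangent}

A \emph{general} point is one outside a countable union of proper subvarieties, which may depend on the data already chosen. A subspace of $\fa$ is \emph{rational} if it is the Lie algebra of an abelian subvariety. There are countably many of these.

\begin{fact}[Ax \cite{Ax72}]\label{fact:Ax}
Let $u:P\to\fa$ and $f:P\to\C^r$ be holomorphic maps on a connected complex manifold. Let $\fb$ be the smallest rational subspace modulo which $u$ is constant. Then
\[
\trdeg_\C\C(f,u,\exp u)\geq\dim\fb+\rank \mathrm{d}(f,u).
\]
\end{fact}

Let $W\subseteq A$ be a subvariety of codimension $d$. At a smooth point $w$, regard the tangent space as a subspace $T_w\subseteq\fa$, choose a linear map $p_w:\fa\to\C^d$ with kernel $T_w$, and put $\omega_w=\det p_w\in\bigwedge^d\fa^*$. Let $\cP(W)$ be the span of the forms $\omega_w$. For a field $F\supseteq\C$ and a subspace $S\subseteq\fa\otimes F$, put
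\[
\rho(S)=\dim p_w(S)\quad\text{for general }w\in W.
\]
The function $\rho$ depends only on $\cP(W)$, since $\rho(S)\geq j$ exactly when the contraction of $\cP(W)$ with $\bigwedge^jS$ is non-zero. By generic smoothness,
\begin{equation}\label{eq:codim}
\dim A/B-\dim W_B=d-\rho(\fb).
\end{equation}

\begin{lemma}\label{lem:class}
Normalise the $\omega_w$ to have length $1$. The Hermitian form $\xi\mapsto\int_W|\omega_w(\xi)|^2$ on $\bigwedge^d\fa$ depends only on the homology class of $W$, and its kernel is the annihilator of $\cP(W)$. In particular, $\cP(W)$ and $\rho$ depend only on that class.
\end{lemma}

\begin{proof}
Up to a constant, the integral is $\int_W\beta\wedge\bar\beta$, where $\beta$ is the contraction of $\mathrm{d}x_1\wedge\dots\wedge\mathrm{d}x_n$ with $\xi$. This is a closed form on $A$. The statement about the kernel is immediate.
\end{proof}

By Stein factorisation, the components of the general fibres of a morphism from an irreducible variety belong to one irreducible family. So the components of the general fibres $V_x$ are homologous, and by \eqref{eq:codim} condition \eqref{eq:fibrewise} is the same for all of them.

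\subsection{Cyclic flats}

We borrow a term from the theory of matroids and $q$-matroids; compare \cite{GJ24}. A subspace $U\subseteq\fa$ is a \emph{flat} if $\rho(U')>\rho(U)$ for all $U'\supsetneq U$. It is \emph{cyclic} if $\rho(U')=\rho(U)$ for every hyperplane $U'$ of $U$. Note that $\fa$ is a flat and $0$ is cyclic.

\begin{lemma}\label{lem:flats}
\begin{enumerate}
\item There are finitely many cyclic flats, and they are rational.
\item For every field $F\supseteq\C$ and subspace $S\subseteq\fa\otimes F$, there is a cyclic flat $U$ with
\begin{equation}\label{eq:rank}
\rho(S)=\rho(U)+\dim S/(S\cap U).
\end{equation}
\item If $U$ is a sum of cyclic flats, then $\widehat U=\{x:\rho(U+\C x)=\rho(U)\}$ is a cyclic flat with $\rho(\widehat U)=\rho(U)$. The operation $U\mapsto\widehat U$ preserves inclusions.
\end{enumerate}
\end{lemma}

\begin{proof}
The inequality $\leq$ in \eqref{eq:rank} holds for all subspaces $S$ and $U$. We first show that if $F=\C$, then equality holds for some rational $U$. Take a general $w=\exp u_0\in W$. Near $u_0$ the map $\exp^{-1}(W)\to\fa/S$ has constant rank, so its fibre through $u_0$ is locally a connected manifold $P$ of dimension $\dim S-\rho(S)$. Let $\fb$ be the smallest rational subspace with $P\subseteq u_0+\fb$. The Zariski closure of $P$ has dimension at most $\dim(S\cap\fb)$. That of $\exp P$ lies in $W\cap(w+B)$ and contains $w$, so it has dimension at most $\dim(T_w\cap\fb)=\dim\fb-\rho(\fb)$. Fact~\ref{fact:Ax} gives
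\[
\dim(S\cap\fb)+\dim\fb-\rho(\fb)\geq\dim\fb+\dim S-\rho(S),
\]
as required.

Apply this to a cyclic flat $S$. Then $\rho(S+\fb)\leq\rho(\fb)+\dim S/(S\cap\fb)=\rho(S)$, so $\fb\subseteq S$. A hyperplane of $S$ containing $\fb$ would have smaller $\rho$, so $S=\fb$. The cyclic flats thus form a countable constructible subset of the Grassmannians, which proves (1).

For (2) with $F=\C$, choose $U$ satisfying \eqref{eq:rank} with $\rho(U)$ minimal and, subject to that, $\dim U$ maximal. A larger space with the same $\rho$, or a hyperplane with smaller $\rho$, would also satisfy \eqref{eq:rank}. So $U$ is a cyclic flat. By (1), the statement is first order, so it passes from $\C$ to the algebraic closure of any $F$.

For (3), we use the following observation, with $w$ general.
\begin{equation}\label{eq:hyperplane}
\parbox{0.85\textwidth}{If $U_0\subseteq U$ is cyclic and $U'$ is a hyperplane of $U$ not containing $U_0$, then $p_wU'\supseteq p_w(U'\cap U_0)=p_wU_0$, and so $p_wU'=p_wU$.}
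\end{equation}
It shows that a sum $U$ of cyclic subspaces is cyclic. Now $\widehat U$ consists of the $x$ with $p_wx\in p_wU$ for general $w$. It is therefore a flat, it increases with $U$, and $\rho(\widehat U)=\rho(U)$. It is cyclic by \eqref{eq:hyperplane}.
\end{proof}

\subsection{Flags}

A \emph{flag} is a chain $\fa=\fb_0\supsetneq\fb_1\supsetneq\dots\supsetneq\fb_m=0$ in which $\fb_1,\dots,\fb_{m-1}$ are cyclic flats. There are finitely many flags. For each we fix complements $\fb_{k-1}=\fa_k\oplus\fb_k$, identify $\fa_k$ with the Lie algebra of $A_k=B_{k-1}/B_k$, and put
\[
d_k=\rho(\fb_{k-1})-\rho(\fb_k).
\]
Let $W_k\subseteq A_k$ be a translate of a component of a general fibre of $W_{B_k}\to W_{B_{k-1}}$. It has codimension $d_k$, and $\cP(W_k)$ is independent of the choices by Lemma~\ref{lem:class}. Put $\gr W=\prod W_k\subseteq\prod A_k$.

For general $w$ we may choose $p_w:\bigoplus\fa_k\to\bigoplus\C^{d_k}$ block triangular, with $p_w\fb_k=\bigoplus_{j>k}\C^{d_j}$, and with first diagonal block depending only on $w$ modulo $B_1$. Let $\bar p_w$ be its block diagonal part. The kernel of the $k$-th block is the tangent space to the fibre of $W_{B_k}\to W_{B_{k-1}}$ at the image of $w$.

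\begin{lemma}\label{lem:graded}
Let $0\leq j\leq m$.
\begin{enumerate}
\item Let $w$ be general, and let $\omega_k$ be the determinant of the $k$-th block of $\bar p_w$. As $w'$ runs over the general points of the component of $W\cap(w+B_j)$ through $w$, the forms $\det\bar p_{w'}$ span
\[
\omega_1\otimes\dots\otimes\omega_j\otimes\cP(W_{j+1})\otimes\dots\otimes\cP(W_m).
\]
For $j=0$ this space is $\cP(\gr W)$.
\item Every cyclic flat of $\prod_{k>j}W_k$ has the form $\bigoplus_{k>j}U_k/\fb_k$, where each $U_k$ is a cyclic flat of $W$ with $\fb_k\subseteq U_k\subseteq\fb_{k-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Use descending induction on $j$. The component for $j-1$ maps onto a component of a general fibre of $W_{B_j}\to W_{B_{j-1}}$, along which $\omega_j$ spans $\cP(W_j)$. The statement for $j$ applies to the general fibres of this map.

(2) The tangent spaces of the product are invariant under independent scalings of the factors $\fa_k$. This connected group permutes the finitely many cyclic flats, so it fixes each of them. Hence a cyclic flat is a direct sum $\bigoplus U_k/\fb_k$, and each summand is a cyclic flat of $W_k$. The rank function of $W_k$ is $U/\fb_k\mapsto\rho(U)-\rho(\fb_k)$. So it remains to check the two conditions on $U_k$ for hyperplanes not containing $\fb_k$, and for extensions by a vector outside $\fb_{k-1}$. The first follows from \eqref{eq:hyperplane}, since $\fb_k$ is cyclic. The second holds because $\fb_{k-1}$ is a flat.
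\end{proof}

\section{Boxes}\label{sec:boxes}

The aim of this section is the following statement, which supplies the region described in Section~\ref{sec:example}. Nothing else from this section is used later. Let $Q$ be the closed unit cube in $\C^d=\R^{2d}$.

\begin{proposition}\label{prop:patch}
Let $W\subseteq A$ have codimension $d\geq1$. Let $X\subseteq\fa$ be a subvariety of dimension $d$ such that some $p_w:X\to\C^d$ is dominant, and let $X^\circ\subseteq X$ be Zariski open and dense. Then there are a flag, integers $0<a_1<\dots<a_m$, and holomorphic maps $\varphi_k$ from a neighbourhood of $\{0\}\times Q\subseteq\C\times\C^d$ to $\fa_k$, such that the map
\[
x(\eps,s)=\sum_{k=1}^m\eps^{-a_k}\varphi_k(\eps,s)
\]
has the following properties for small $\eps\neq0$, where $e=\sum a_kd_k$:
\begin{enumerate}
\item it takes values in $X^\circ$;
\item for some $\omega\in\cP(W)$ we have $\left|\omega\left(\partial x/\partial s_1,\dots,\partial x/\partial s_d\right)\right|\gg|\eps|^{-e}$ on $Q$.
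\end{enumerate}
\end{proposition}

\subsection{Boxes over valued fields}

Valuations may have any rank, are trivial on $\C$, and are written multiplicatively. For a valued field $L$ we write $\cO$, $\fm$ and $\widetilde L$ for the valuation ring, its maximal ideal and the residue field. If $U\subseteq\fa$ is a subspace, $U_\cO$ means $U\otimes\cO$.

The volume of a finitely generated submodule of $L^d$ is the largest absolute value of the determinant of $d$ of its elements. We write $[M':M]$ for $\vol M'/\vol M$. For a finitely generated $\cO$-module $M\subseteq\fa\otimes L$, or a tuple generating it, put
\[
\Psi(M)=\max\{|\omega(x_1,\dots,x_d)|:\omega\in\cP(W),\ x_i\in M\}.
\]
Then $\vol(p_wM)\leq\Psi(M)$, with equality for general $w$.

A \emph{box} is a module attached to a flag and to \emph{radii} $r_k\in L$ by
\[
N=\bigoplus_k r_k\,\fa_{k,\cO}=\sum_k r_k\,\fb_{k-1,\cO},\qquad 0<|r_1|<\dots<|r_m|.
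\]
Weak inequalities also give a box, after shortening the flag. For general $w$ we have $p_wN=\bigoplus r_k\cO^{d_k}$, so $\Psi(N)=\prod|r_k|^{d_k}$. Dividing by the radii identifies $N/\fm N$ with $\bigoplus\fa_k\otimes\widetilde L$, and we call the image of $x\in N$ its \emph{reduction}. With this identification,
\begin{equation}\label{eq:reduction}
\text{the reduction of }p_w:N\to p_wN\text{ is }\bar p_w.
\end{equation}

We need two ways of making boxes. By Lemma~\ref{lem:flats}(3), the sum of two boxes is contained in a box with the same image under a general $p_w$. Secondly, suppose that $\widetilde L$ is itself valued, and that $\bar N$ is a box over $\widetilde L$ for $\gr W$, or the direct sum of a non-zero multiple of $\fa_{1,\cO}$ and a box for $\prod_{k>1}W_k$. By Lemma~\ref{lem:graded}(2), the preimage of $\bar N$ in $N$ is a box for the composite valuation on $L$. We call it the \emph{lift} of $\bar N$.

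The proof of the next lemma follows the pattern of Langton's elementary modifications \cite{Lan75} and of Murota's algorithm for degrees of determinants \cite{Mur95}.

\begin{lemma}\label{lem:ascent}
Let $L$ be discretely valued, let $M\subseteq\fa\otimes L$ be a free $\cO$-module of rank $d$, and let $N$ be a box with $p_wN\subseteq p_wM$ for general $w$. Then there is a box $N^*\supseteq N$ with $p_w(M\cap N^*)=p_wN^*$ for general $w$.
\end{lemma}

\begin{proof}
We use induction on the length of $p_wN/p_w(M\cap N)$. As $p_w$ is injective on $LM$, we have $M\cap N=LM\cap N$. So the reduction $T$ of $M\cap N$ has dimension $d$. If $\bar p_w$ is injective on $T$, then $N^*=N$ works, by \eqref{eq:reduction} and Nakayama's lemma.

Suppose not, and let $S\subseteq T$ be the reduction of $\fm M\cap N$. If $x\in M\cap N$ and $p_wx\in\fm\,p_wN$, then $x\in\fm M$. So $S$ contains $T\cap\ker\bar p_w$. By Lemma~\ref{lem:graded}(1) this means that $\bar\rho(S)<\dim S$, where $\bar\rho$ is the rank function of $\gr W$. Take a cyclic flat $U$ of $\gr W$ satisfying \eqref{eq:rank} for $S$. Then
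\[
\dim(S\cap U)>\bar\rho(U)\qquad\text{and}\qquad\bar p_wU=\bar p_w(S\cap U),
\]
the latter because $\bar\rho(S)\leq\bar\rho(S\cap U)+\dim S/(S\cap U)$.

Let $\varpi$ be a uniformiser, and define $N^+\supseteq N$ by letting $\varpi N^+$ be the preimage of $U\otimes\widetilde L$ in $N$. This is a box by Lemma~\ref{lem:graded}(2). We have $p_w(\varpi N^+)\subseteq p_w(\fm M)+\fm\,p_wN\subseteq\fm\,p_wM$, so $N^+$ again satisfies the hypothesis. Finally, $p_wN^+/p_wN$ has length $\bar\rho(U)$, while $(M\cap N^+)/(M\cap N)$ has length $\dim(T\cap U)>\bar\rho(U)$. Thus the length has dropped.
\end{proof}

A derivation $D$ of $L$ is \emph{bounded} if $|Df|\leq|f|$ for all $f$. Bounded derivations preserve $N$ and $p_wN$ for every box $N$, and they induce derivations of $\widetilde L$.

\begin{fact}[{\cite[\S\S6.2--6.3]{ADH17}}, where the term is `monotone']\label{fact:monotone}
In residue characteristic $0$, the extension of a bounded derivation to an algebraic extension of valued fields is bounded.
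\end{fact}

Call a transcendence basis $u$ of $L/E$ \emph{orthogonal} if $|\sum c_\alpha u^\alpha|=\max|c_\alpha u^\alpha|$ for all polynomials over $E$. For instance, units whose residues are algebraically independent over $\widetilde E$ have this property. By Fact~\ref{fact:monotone}, the derivations $u_i\,\partial/\partial u_i$ are then bounded, and so they form an $\cO$-basis of the bounded $E$-derivations of $L$. For the same reason, every bounded derivation of $E$ extends to a bounded derivation of $L$ killing $u$.

\subsection{Extremal configurations}

Let $F\supseteq\C$ be a field, $t$ a variable, and $K$ a finitely generated extension of $F(t)$ of transcendence degree $d$. Let $z\in\fa\otimes K$ be \emph{transverse}, meaning that $z^*\omega\neq0$ in $\Omega^d_{K/F(t)}$ for some $\omega\in\cP(W)$. Equivalently, $p_wz$ is a transcendence basis of $K/F(t)$ for general $w$.

A \emph{configuration} for these data consists of:
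\begin{itemize}
\item a valued field $L\supseteq K$, with valuation trivial on $F$ and $|t|<1$;
\item a \emph{centre} $b\in\fa\otimes L$ and a box $N\supseteq\fa_\cO$ with $z-b\in N$;
\item bounded $F(t,b)$-derivations $D_1,\dots,D_d$ of $L$ with $\Psi(D_1z,\dots,D_dz)\neq0$.
\end{itemize}
Its \emph{defect} is $\Psi(N)/\Psi(D_1z,\dots,D_dz)$. This is at least $1$, because $D_iz=D_i(z-b)\in N$. Its \emph{offset} is the least $|c|\geq1$ such that $b\in cN$.

The configuration is \emph{divisorial} if $b$ is zero or has coordinates algebraically independent over $K$, the extension $L/K(b)$ is finite, the valuation comes from a prime divisor on a model of $L/F$, and the radii are rational powers of $t$.

\begin{theorem}\label{thm:box}
There is a divisorial configuration with centre $0$ and defect $1$.
\end{theorem}

\begin{proof}[Proof of Proposition~\ref{prop:patch}]
Apply Theorem~\ref{thm:box} with $F=\C$, $K=\C(X)(t)$ and $z=tx$, where $x$ is the generic point of $X$. Choose units $s_1,\dots,s_d\in L$ with algebraically independent residues. Near a general point of the divisor, on a smooth model, $t$ is a power of a local analytic equation $\eps$ for the divisor, and $(\eps,s)$ are local coordinates. In a small neighbourhood of that point, $x$ is holomorphic with values in $X^\circ$ where $\eps\neq0$.

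Let $a_k>0$ be the order of the pole of $r_k/t$. Since $tx\in N$, the map $x$ has the required form. The derivations $\partial/\partial s_i$ generate the bounded $\C(t)$-derivations. As the defect is $1$, some $\omega(\partial x/\partial s_1,\dots,\partial x/\partial s_d)$ has a pole of order exactly $e$. An affine change of the coordinates $s$ finishes the proof.
\end{proof}

To prove Theorem~\ref{thm:box} we first show that extremal configurations exist. The principle that norms of top-degree forms are maximised at monomial valuations is well known; compare \cite{MN15}.

\begin{lemma}\label{lem:min}
\begin{enumerate}
\item There is $\gamma\in\Q_{\geq0}$ such that every configuration with centre $0$ has defect at least $|t|^{-\gamma}$, with equality for a divisorial one.
\item Suppose that configurations of defect $1$ exist. There is $\gamma\in\Q_{\geq0}$ such that all of them have offset at least $|t|^{-\gamma}$, with equality for a divisorial one whose centre has algebraically independent coordinates over $K$.
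\end{enumerate}
\end{lemma}

\begin{proof}
In (2), we may add to $b$ a vector of new variables, with the Gauss valuation and killed by the $D_i$. This changes neither the defect nor the offset. So in both parts the extension $K(b)/F(t,b)$ may be regarded as fixed. Let $(\omega_j)$ be a basis of $\cP(W)$.

By weak toroidalisation \cite[Theorem~1.1]{ADK13}, this extension is induced by a morphism $\mathcal X\to\mathcal S$ of smooth complete $F$-varieties which is toroidal for strict normal crossings divisors, and the complement of the divisor $\Delta\subseteq\mathcal X$ can be taken inside any given dense open subset of a model. In characteristic $0$ such a morphism is log smooth, so the sheaf $\Omega_{\mathcal X/\mathcal S}(\log)$ of relative logarithmic forms is locally free of rank $d$. We arrange that the following have no zeros or poles off $\Delta$, unless they vanish identically: $t$, the forms $z^*\omega_j$, and the coordinates of $b$ and $z-b$ in a basis adapted to each flag.

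Take a configuration. Near the centre of its valuation on $\mathcal X$, let $u_1,\dots,u_l$ be equations for the components of $\Delta$ passing through it, let $\theta$ generate $\bigwedge^d\Omega_{\mathcal X/\mathcal S}(\log)$, and write $z^*\omega_j=f_j\theta$. The non-zero $f_j$ and the non-zero functions listed above are units times monomials in the $u_i$. A bounded derivation takes values in $\cO$ on logarithmic forms, so
\begin{equation}\label{eq:logbound}
\Psi(D_1z,\dots,D_dz)\leq\max_j|f_j|.
\end{equation}
Conversely, any non-negative rational weights on the $u_i$ for which $t$ has weight $1$ define a monomial valuation, which is divisorial. Logarithmic vector fields preserve monomial ideals, so they are bounded for it. A local basis of the relative logarithmic vector fields then gives equality in \eqref{eq:logbound}. By Fact~\ref{fact:monotone} we may adjoin a root of $t$ to serve for the radii.

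Now replace the left side of \eqref{eq:logbound} by the right side in the definition of the defect, and in (2) ask that the result be at most $1$. Split into finitely many cases, according to the stratum of $\Delta$, the flag, and the terms attaining each maximum. In each case, the constraints become weak rational linear inequalities in the additive valuations of the $u_i$, the $r_k$ and $t$. The quantity to be minimised is linear in these, and it is non-negative at rational points by the previous paragraph. Normalising the valuation of $t$ to $1$, a minimum $\gamma$ is attained at a rational point. The resulting linear inequality then holds in every ordered $\Q$-vector space, hence for valuations of any rank.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:box}}

We use induction on $n=\dim A$, for all $A$, $W$, $F$, $K$ and $z$ at once. If $d=0$, take any extension of the $t$-adic valuation and any large box. So assume $d\geq1$. Steps 1 and 2 produce a configuration of defect $1$, and Step 3 moves its centre to $0$.

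\paragraph{Step 1: Expanding around a configuration of least defect.}
Take a divisorial configuration with centre $0$ as in Lemma~\ref{lem:min}(1). Let $M\subseteq N$ consist of the vectors $Dz$, for $D$ a bounded $F(t)$-derivation of $L$. It is free of rank $d$, and by minimality the defect is $[p_wN:p_wM]$ for general $w$.

Choose $r\in L$ with $|r|$ maximal such that $r\cO^d\subseteq p_wM$ for general $w$. Lemma~\ref{lem:ascent}, applied to the box $r\fa_\cO$, gives a box $N^*\supseteq r\fa_\cO$ with $p_w(M\cap N^*)=p_wN^*$. Until the end of Step 2, the notation $\fa_k$, $d_k$, $W_k$, $r_k$ refers to $N^*$. The maximality of $|r|$ gives $|r_1|=|r|$ and $d_1\geq1$.

Fix a general $w$, and write $p_wN^*=\bigoplus_{i=1}^dc_i\cO$, where $c_i=r_k$ for $i$ in the $k$-th block. Put $y=p_wz$ and $\partial_i=\partial/\partial y_i$. A derivation $D$ over $F(t)$ is determined by $Dy=p_w(Dz)$. So the property of $N^*$ says that $c_i\partial_i$ is bounded and that $c_i\partial_iz\in N^*$. Hence the Taylor map
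\[
\tau(f)=\sum_\alpha\frac{c^\alpha\,\partial^\alpha f}{\alpha!}\,\eta^\alpha,\qquad\eta=(\eta_1,\dots,\eta_d),
\]
embeds $L$, over $F(t)$, into the ring of power series over $L$ with bounded coefficients. The Gauss norm is a valuation on this ring. Let $L'$ be the valued field generated by $L$ and $\tau(L)$, and put $z'=\tau(z)$. Modules over $\cO$ are extended to $L'$ without change of notation. Then
\[
z'-z\in N^*,\qquad p_w(z'-z)=(c_1\eta_1,\dots,c_d\eta_d),
\]
and $L'$ is finite over $L(\eta)$. By \eqref{eq:reduction}, the reduction $\zeta$ of $z'-z$ satisfies $\bar p_w\zeta=\eta$.

We regard $L'$ as an extension of $K$ through $\tau$, so that $z'$ takes the place of $z$. If $|r|\geq1$, then the centre $z$, the box $N^*$ and the $L$-derivations $\partial/\partial\eta_i$ form a configuration of defect $1$.

\paragraph{Step 2: The case $|r|<1$ is impossible.}
Suppose that $|r|<1$. We shall construct a configuration with centre $0$ and smaller defect, by letting $\eta_1,\dots,\eta_{d_1}$ tend to infinity and using the induction hypothesis on the other coordinates.

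Write $\zeta=(\zeta_1,\zeta'')$ according to $\fa=\fa_1\oplus\fa''$, where $\fa''=\bigoplus_{k>1}\fa_k$. Put
\[
W''=\prod_{k>1}W_k,\qquad t'=1/\eta_1,\qquad F'=\widetilde L(\eta_2/\eta_1,\dots,\eta_{d_1}/\eta_1).
\]
The residue field of $L'$ is finitely generated of transcendence degree $d-d_1$ over $F'(t')$, and $t'\zeta''$ is transverse for $W''$, since $\bar p_w\zeta=\eta$. By induction, there are a finite extension $L_1$ of that residue field, a divisorial valuation on $L_1/F'$ with $|\eta_1|>1$, and a box $N''$ for $W''$ such that
\begin{equation}\label{eq:IH}
\eta_1\fa''_\cO\subseteq N'',\qquad\zeta''\in N'',\qquad\Psi(\{D\zeta''\}_D)=\Psi(N'').
\end{equation}
Here $D$ runs over the bounded $F'(t')$-derivations of $L_1$, and $\Psi$ refers to $W''$.

Replace $L'$ by a finite extension with residue field $L_1$, and give it the composite valuation. This does not change the valuation on $L$, and $|r|<|r\eta_1|<1$. Let $N'$ be the lift to $N^*$ of $\eta_1\fa_{1,\cO}\oplus N''$. It contains $r\eta_1\fa_\cO$. The $\fa_1$-component of $z'-z$ lies in $\fa_\cO\subseteq N$, because $|r|<1$, and the other components lie in $N'$. So
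\begin{equation}\label{eq:newbox}
z'\in N+N'.
\end{equation}

Lift to $L'$ a family of $d-d_1$ units of $L_1$ with residues algebraically independent over $F'$. Together with $\eta_1,\dots,\eta_{d_1}$, these lifts form an orthogonal basis $u$ of $L'/L$. Put $E_i=u_i\,\partial/\partial u_i$.

Now let $w'$ be a general point of the component of $W\cap(w+B_1)$ through $w$, and write $p=p_{w'}$ and $\bar p=\bar p_{w'}$. The conditions of generality imposed on $w$ also hold for $w'$, and the first block of $\bar p$ is that of $\bar p_w$. Thus the first $d_1$ coordinates of $\bar p\zeta$ are $\eta_1,\dots,\eta_{d_1}$, and the others lie in $\bar pN''$. It follows that
\begin{equation}\label{eq:small}
p(z'-z)\in pN'.
\end{equation}
Hence the vectors $p(E_iz')=E_i\,p(z'-z)$ lie in $pN'$. The matrix $(E_i\,\bar p\zeta)_i$ over $L_1$ is block triangular. By \eqref{eq:IH} and Lemma~\ref{lem:graded}(1) with $j=1$, its determinant has absolute value $|\eta_1|^{d_1}\Psi(N'')$. So the vectors $p(E_iz')$ span a module of the same volume as $pN'$, that is, they generate $pN'$.

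Let $M'$ consist of the vectors $Dz'$, for $D$ a bounded $F(t)$-derivation of $L'$. We have shown that $pM'\supseteq pN'$. Each bounded $F(t)$-derivation $D$ of $L$ has a bounded extension to $L'$, and $p(Dz')-p(Dz)\in pN'$ by \eqref{eq:small}. Therefore $pM'\supseteq p(M+N')$.

Enlarge $N+N'$ to a box with the same image under $p$. By \eqref{eq:newbox} we obtain a configuration with centre $0$ whose defect is at most
\[
[p(N+N'):p(M+N')]\leq[pN:pM+r\eta_1\cO^d]<[pN:pM].
\]
The first inequality holds because $r\eta_1\fa_\cO\subseteq N\cap N'$. The second holds because $|r|$ is the least absolute value of an elementary divisor of $pM$. This contradicts Lemma~\ref{lem:min}(1).

We conclude that configurations of defect $1$ exist for all data in dimension $n$.

\paragraph{Step 3: Moving the centre.}
Take a divisorial configuration of defect $1$ as in Lemma~\ref{lem:min}(2), with centre $b$, box $N$ and offset $|c|$. Suppose that $|c|>1$. Let $E$ be generated over $F(t,b)$ by the radii of $N$; we may take $c\in E$. Let $g$ act by $r_k$ on $\fa_k$, so that $N=g\fa_\cO$, and let $\zeta$ be the reduction of $z-b$.

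Since the defect is $1$, \eqref{eq:reduction} shows that some form in $\cP(\gr W)$ is non-zero on $(D_1\zeta,\dots,D_d\zeta)$. So $\widetilde L/\widetilde E$ has transcendence degree $d$, and the $D_i$ induce a basis of its derivations. For a new variable $t'$, the vector $t'\zeta$ is transverse for $\gr W$ and the extension $\widetilde L(t')/\widetilde E(t')$. By Steps 1 and 2 and Lemma~\ref{lem:min}(2), it has a divisorial configuration of defect $1$, with field $L_1$, box $N_1$, and a centre $\beta$ with algebraically independent coordinates.

Give $L(t',\beta)$ the Gauss valuation, and let $L'$ be a finite extension with residue field $L_1$. Extend the $D_i$ to $L'$ so that they kill $t'$ and $\beta$. The $d$ derivations of the configuration on $L_1$ lift to integral linear combinations $D_i'$ of the $D_i$. These are bounded for the composite valuation on $L'$. Indeed, some power of any non-zero element of $L'$ is a power of $t$ times a unit $f$ for the coarse valuation, and $D_i'f/f$ reduces to an element of the valuation ring of $L_1$.

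We now use the composite valuation, which agrees with the old one on $E$. Let $N'$ be the lift of $t'^{-1}N_1$, and put $b'=b+g\beta/t'$. Then $z-b'\in N'$. By \eqref{eq:reduction} and Lemma~\ref{lem:graded}(1), the centre $b'$, the box $N'$ and the $D_i'$ form a configuration of defect $1$. Both $b$ and $g\beta/t'$ lie in $c\,g\fa_\cO$, the latter because $|c|>1$ already for the coarse valuation. Also $g\fa_\cO\subseteq t'N'$. So the new offset is at most $|ct'|<|c|$, a contradiction.

Thus $b\in N$. Then $z\in N$, and we may replace $b$ by $0$. Lemma~\ref{lem:min}(1) now gives a divisorial configuration with centre $0$ and defect $1$. \qed

\section{The fibrewise rotund case}\label{sec:count}

Let $V\subseteq\fa\times A$ be a subvariety, with $X$ and $W$ as in the introduction, and let $d$ be the codimension of $W$. Fix a dense Zariski open set $X^\circ\subseteq X$ over which $V$ is flat, with reduced fibres all of whose components are homologous to $W$. We prove a quantitative statement from which Theorem~\ref{thm:main} follows.

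\begin{theorem}\label{thm:count}
Let $d\geq1$, and let $x(\eps,s)$ be a map with values in $X^\circ$ having the form and the properties described in Proposition~\ref{prop:patch}. If $1/\eps$ is a sufficiently large integer, then $x(\eps,Q)$ contains $\gg\eps^{-2e}$ points $x$ with $(x,\exp x)\in V$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $d=0$, then $V=X\times A$ and there is nothing to prove. Otherwise, by \eqref{eq:codim}, condition \eqref{eq:fibrewise} says that $\rho(\fb)+\dim X_B\geq d$ for all $B$. By Lemma~\ref{lem:flats}, the tangent space $S$ to $X$ at a general point has $\rho(S)=d$. Cutting with a suitable affine subspace through that point, we find a subvariety $X'\subseteq X$ of dimension $d$ which meets $X^\circ$ and on which some $p_w$ is dominant. Proposition~\ref{prop:patch} for $X'$ and Theorem~\ref{thm:count} give exponential points over $X^\circ$. Since $X^\circ$ can be shrunk at will, their projections are Zariski dense in $X$.
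\end{proof}

Below, `definable' refers to the o-minimal structure $\R_{\mathrm{an}}$. The restriction of $\exp$ to any bounded semialgebraic set is definable. We fix a compact fundamental parallelepiped $\cF$ for $\Lambda$.

\begin{fact}[{see \cite[Chapters 4--5]{YC04}}]\label{fact:cover}
Consider a definable family of subsets of a fixed bounded subset of $\R^l$. Uniformly over the members of dimension at most $j$, the $j$-dimensional volume is bounded, and the number of cubes met in a grid of side $h\leq1$ is $O(h^{-j})$. In particular, the finite members have bounded size.
\end{fact}

The rest of this section proves Theorem~\ref{thm:count}. Implied constants do not depend on $\eps$, and we write $x(s)$ for $x(\eps,s)$. The pairs $(s,w)$, with $s$ near $Q$ and $w\in V_{x(s)}$, form an analytic set of pure dimension $n$. Let $\cV$ be its compact part lying over $Q$, and put
\[
\delta(s,w)=w-\exp x(s),\qquad \mu(a)=\#\{v\in\cV:\delta(v)=a\}.
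\]

\paragraph{Proof outline.}
\begin{enumerate}
\item The average of $\mu$ over $A$ is $\gg\eps^{-2e}$.
\item Along almost every segment in $A$, only $O(\eps^{1-2e})$ solutions reach $\partial Q$.
\item Hence $\mu\gg\eps^{-2e}$ almost everywhere.
\item These solutions are well separated, so we can let $a$ tend to $0$.
\end{enumerate}

\paragraph{Step 1: The average number of solutions.}
At almost every point $(s,w)$, the tangent space of $\cV$ is $\{(\sigma,\nu\sigma+\xi):\sigma\in\C^d,\ \xi\in T_w\}$. Here $T_w$ is the tangent space of the fibre $V_{x(s)}$, and $\nu:\C^d\to T_w^\perp$ is linear. With $\omega_w$ of length $1$, the area formula gives
\begin{equation}\label{eq:area}
\int_A\mu=\int_Q\int_{V_{x(s)}}\bigl|\omega_w(\partial x/\partial s-\nu)\bigr|^2,
\end{equation}
where a $d$-form is evaluated on the columns of a matrix.

Let $g$ act by $\eps^{-a_k}$ on $\fa_k$. Since $p_w$ is block triangular for general $w\in W$, we have $\|g^*\omega\|\ll\eps^{-e}\|\omega\|$ for a basis of $\cP(W)$, hence for all $\omega\in\cP(W)$. By Lemma~\ref{lem:class}, this applies to every $\omega_w$ in \eqref{eq:area}. As $g^{-1}\partial x/\partial s$ is bounded, $|\omega_w(\partial x/\partial s)|\ll\eps^{-e}$. On the other hand, Lemma~\ref{lem:class} and Proposition~\ref{prop:patch}(2) give
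\[
\int_{V_{x(s)}}|\omega_w(\partial x/\partial s)|^2\gg\eps^{-2e}.
\]

The volume of $\cV$ is $\int_Q\int_{V_{x(s)}}\det(1+\nu^*\nu)$, and it is bounded by Fact~\ref{fact:cover}. So $\|\nu\|\leq\eps^{-1/2}$ outside a set of measure $O(\eps)$. Where this bound holds, $\|g^{-1}\nu\|\ll\eps^{1/2}$, so subtracting $\nu$ changes $\omega_w(\partial x/\partial s)$ by $O(\eps^{1/2-e})$. Therefore
\begin{equation}\label{eq:average}
\int_A\mu\gg\eps^{-2e}.
\end{equation}

\paragraph{Step 2: Solutions on the boundary.}
Fix $\xi\in\cF$. For $a\in A$, consider the segment $\gamma(\tau)=a+\exp(\tau\xi)$, where $0\leq\tau\leq1$. Put
\[
Y_k=\{(s,\tau)\in\partial Q\times[0,1]:\exp x(s)+\gamma(\tau)\in V_{x(s)}+B_k\}
\]
and $q_k=d_{k+1}+\dots+d_m$. Then $Y_1\supseteq\dots\supseteq Y_m$, and the points of $Y_m$ correspond to the solutions of $\delta=\gamma(\tau)$ over $\partial Q$.

By \eqref{eq:codim}, the set $V_{x(s)}+B_k$ has complex codimension $d-q_k$. As $\partial Q\times[0,1]$ has real dimension $2d$, the triples $(s,\tau,a)$ with $(s,\tau)\in Y_k$ form a definable set of dimension $2n+2q_k$. So for almost all $a$ we have $\dim Y_k\leq2q_k$ for every $k$. Take such an $a$.

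Divide $Q$ into closed cubes of side $\eps^{a_k}$, which we call \emph{$k$-cubes}. These subdivisions are nested, because $1/\eps$ is an integer. On a $k$-cube $C$, the map $x(s)$ varies by $O(1)$ modulo $\fb_k$. So over $C$, the condition defining $Y_k$ involves only the exponential of a bounded argument, and a translation by a point of $A/B_k$, which we treat as a parameter. After rescaling $C$ to the unit cube, the sets $Y_k\cap(C\times[0,1])$ thus belong to one definable family, independent of $\eps$, $C$, $a$ and $\xi$.

By Fact~\ref{fact:cover}, for $k<m$ the projection of such a set meets $O(\eps^{-2q_k(a_{k+1}-a_k)})$ of the $(k+1)$-cubes in $C$. For $k=m$ the set has $O(1)$ points. Finally, $\partial Q$ meets $O(\eps^{-(2d-1)a_1})$ of the $1$-cubes. Since
\[
(2d-1)a_1+\sum_{k<m}2q_k(a_{k+1}-a_k)=2e-a_1,
\]
multiplying these bounds gives
\begin{equation}\label{eq:boundary}
\#Y_m\ll\eps^{a_1-2e}\leq\eps^{1-2e}.
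\end{equation}

\paragraph{Step 3: Following the solutions.}
The images under $\delta$ of the singular points and of the critical points lie in a countable union of complex submanifolds of $A$ of positive codimension. So for almost all $a$ the segment $\gamma$ avoids them, and $\delta$ is a local isomorphism at every point over $\gamma$.

Each of the $\mu(a)$ preimages of $a$ then starts a lift of $\gamma$. By compactness of $\cV$, the lift continues until it meets the boundary over $\partial Q$ or reaches $\tau=1$. Distinct lifts are at distinct points at each time. Hence \eqref{eq:boundary} gives
\[
\mu(a)\leq\mu(a+\exp\xi)+O(\eps^{1-2e}).
\]
By Fubini's theorem, $\mu(a)\leq\mu(a')+O(\eps^{1-2e})$ for almost all $(a,a')\in A^2$. Integrating over $a$ and using \eqref{eq:average}, we get $\mu(a')\gg\eps^{-2e}$ for almost all $a'$, once $\eps$ is small.

\paragraph{Step 4: Passing to the limit.}
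For almost all $a'$ the fibre $\delta^{-1}(a')$ is finite. As in Step 2, it then has $O(1)$ points over each $m$-cube, so it meets the preimages of $\gg\eps^{-2e}$ of these cubes. Let $a'\to0$ with $\eps$ fixed. There are finitely many cubes and their preimages in $\cV$ are compact, so the same holds for $\delta^{-1}(0)$. Each point lies in boundedly many cubes, so we obtain $\gg\eps^{-2e}$ values of $s$ with $\exp x(s)\in V_{x(s)}$.

By Proposition~\ref{prop:patch}(2), the map $s\mapsto x(s)$ is an immersion. Its fibres are therefore finite, and of bounded size by Fact~\ref{fact:cover}. This proves Theorem~\ref{thm:count}. \qed

\section{Projections of dimension at most two}\label{sec:small}

For Theorem~\ref{thm:small} we need density in $V$, and not only in $X$, when $X$ is a curve. For constant fibres, results of this type come from value distribution theory \cite{Yam04,Nog17}. We use point counting instead.

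\begin{proposition}\label{prop:dense}
Let $V\subseteq\fa\times A$ be free, with $\dim V\geq n$ and $\dim X=1$. Then the exponential points are Zariski dense in $V$.
\end{proposition}

\begin{fact}\label{fact:counting}
Let $\eta>0$.
\begin{enumerate}
\item \textup{(\cite{PW06}, \cite[Theorem~3.6]{Pil11})} The integer points of size at most $H$ in a definable set lie in $O(H^\eta)$ blocks contained in the set, taken from finitely many definable families. A block is a connected definable open subset of a semialgebraic manifold.
\item \textup{(\cite{Pil95})} An absolutely irreducible surface of degree $D$ in $\R^l$ has $O(H^{1+1/D+\eta})$ integer points of size at most $H$. The constant depends only on $l$, $D$ and $\eta$.
\item \textup{(\cite{Bog80})} The maximal cosets contained in a Zariski closed subset of $A$ are translates of finitely many abelian subvarieties.
\end{enumerate}
\end{fact}

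\begin{proof}[Proof of Proposition~\ref{prop:dense}]
By freeness and Fact~\ref{fact:Ax}, for each $\lambda\in\fa$ the graph of $x\mapsto\exp(x-\lambda)$ over any non-empty open subset of $X$ is Zariski dense in $X\times A$. This settles the case $V=X\times A$. So assume $\dim V=n$. Then $d=1$, and $V$ is fibrewise rotund by freeness.

Apply Proposition~\ref{prop:patch} and Theorem~\ref{thm:count}. Exactly one $d_k$ is non-zero, and for this $k$ we have $e=a_k$ and $\rho(\fb_k)=0$. So $\fb_k$ is tangent to the general fibres, and $V$ is invariant under $0\times B_k$. With $H=\eps^{-e}$, we have $\gg H^2$ exponential points satisfying
\begin{equation}\label{eq:heights}
|x|\leq H^{O(1)},\qquad|x\bmod\fb_k|\ll H.
\end{equation}

Suppose that all exponential points lie in a proper Zariski closed set $Z\subseteq V$. Consider the definable set $\{(x,u):u\in\cF,\ (x,\exp u)\in Z\}$ and the map $\lambda=x-u$ on it. This map has finite fibres, by the first sentence of the proof, and exponential points correspond to $\lambda\in\Lambda$. Split the set into finitely many definable pieces on which $\lambda$ is injective, and apply Fact~\ref{fact:counting}(1) to their images. The points \eqref{eq:heights} are then accounted for by $O(H^{1/4})$ blocks. After a uniform analytic cell decomposition, each block is a connected open subset of a Nash manifold on which $x$ and $u$ are analytic functions of $\lambda$. We show that each block accounts for $O(H^{3/2})$ of the points, which is a contradiction.

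We may assume that $x$ is not constant on the block. Let $\fb$ be the smallest rational subspace modulo which $u$ is constant there. Complexify the block locally. Since it is Nash, $\trdeg\C(\lambda)=\rank\mathrm{d}\lambda$. So Fact~\ref{fact:Ax}, with $f=\lambda$, gives
\[
\trdeg_{\C(\lambda)}\C(\lambda,x,\exp u)\geq\dim\fb.
\]
As $\dim Z<n$, we have $\fb\neq\fa$. By freeness, $X\to\fa/\fb$ has finite fibres. Since $x-\lambda$ is constant modulo $\fb$, it follows that $x$ is algebraic over $\C(\lambda)$. Hence $\exp u$ is generic over $\C(x)$ in a coset $w_0+B$, and so $X\times(w_0+B)\subseteq V$.

The set $\{w:X\times\{w\}\subseteq V\}$ is Zariski closed and $B_k$-invariant. By Fact~\ref{fact:counting}(3), we may enlarge $B$ so that it contains $B_k$ and belongs to a fixed finite set. We have $\dim A/B\geq2$, since otherwise $V=X\times(w_0+B)$ would not be free.

The images in $\fa/\fb$ of the points \eqref{eq:heights} belonging to our block have size $O(H)$. They lie on the curve $X_B$ and in one coset of the period lattice of $A/B$. If $X_B$ is a line, then by freeness its direction is not rational, so that direction meets the lattice in a group of rank at most $1$, and there are $O(H)$ images. Otherwise $X_B$ is a real surface whose complexification, the product of $X_B$ with its conjugate, is irreducible of degree at least $4$. Then there are $O(H^{3/2})$ images by Fact~\ref{fact:counting}(2). The fibres of $X\to X_B$ have bounded size, so we are done.
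\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
Let $V$ be free and rotund with $\dim X\leq2$. Then $d\leq2$. By Theorem~\ref{thm:main} we may assume that \eqref{eq:fibrewise} fails, so that $\dim X_B<d-\rho(\fb)$ for some $B\neq A$. Freeness gives $\dim X_B\geq1$. Hence $\dim X_B=1$ and $\rho(\fb)=0$, and $V$ is invariant under $0\times B$.

The variety $V_B$ is free and has dimension at least $\dim A/B$. By Proposition~\ref{prop:dense}, it has an exponential point in the image of $V$, as this image contains a dense Zariski open set. So there is $(x,w)\in V$ with $w-\exp x\in B$, and then $(x,\exp x)\in V$ by invariance.

If $n\leq3$, then either $\dim X\leq2$, or $X=\fa$ and Theorem~\ref{thm:main} applies.
\end{proof}

\section{Final remarks}\label{sec:final}

In Theorem~\ref{thm:main}, fibrewise rotundity cannot be weakened to rotundity. For an elliptic curve $E$, the surface
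\[
\{(x_1,x_2,w_1,w_2)\in\C^2\times E^2:x_1=0,\ x_2=\wp(w_1)\}
\]
is closed and rotund. It has no exponential point, because $\wp$ has a pole at $0$. Of course, this surface is not free. So any proof of the rest of Conjecture~\ref{conj} has to use freeness to keep partial solutions away from poles, as Proposition~\ref{prop:dense} does in a special case.

The cases of Conjecture~\ref{conj} not covered here have $A$ non-simple, $3\leq\dim X<n$, and $V$ not fibrewise rotund. They involve iterated exponentials, as in the equation $\wp(\wp(x))=\wp(\wp(x^2))+1$. One would like first to solve the system in a quotient $A/B$, and then to apply Theorem~\ref{thm:box} to the set of partial solutions. That set is only analytic, whereas our proof of Theorem~\ref{thm:box} uses algebraicity in an essential way. We also leave open the Zariski density of the exponential points in $V$ itself in the generality of Theorem~\ref{thm:main}.

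Finally, Section~\ref{sec:count} relies on the compactness of $A$, and Theorem~\ref{thm:main} is false as stated for algebraic tori. The product of the line $x_1=0$ and the curve $w_1+w_2=1$ is rotund, but $1+e^{x_2}=1$ has no solution. It would be interesting to know whether the choice of region made in Section~\ref{sec:boxes} can be combined with freeness to treat fibrewise rotund varieties in the semiabelian setting.

\begin{thebibliography}{AKM23}

\bibitem[ADK13]{ADK13} D.~Abramovich, J.~Denef and K.~Karu. Weak toroidalization over non-closed fields. \emph{Manuscripta Math.} 142 (2013), 257--271.

\bibitem[ADH17]{ADH17} M.~Aschenbrenner, L.~van den Dries and J.~van der Hoeven. \emph{Asymptotic Differential Algebra and Model Theory of Transseries}. Annals of Mathematics Studies 195, Princeton University Press, 2017.

\bibitem[AKM23]{AKM23} V.~Aslanyan, J.~Kirby and V.~Mantova. A geometric approach to some systems of exponential equations. \emph{Int. Math. Res. Not.} 2023, no.~5, 4046--4081.

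\bibitem[Ax72]{Ax72} J.~Ax. Some topics in differential algebraic geometry I: Analytic subgroups of algebraic groups. \emph{Amer. J. Math.} 94 (1972), 1195--1204.

\bibitem[BK18]{BK18} M.~Bays and J.~Kirby. Pseudo-exponential maps, variants, and quasiminimality. \emph{Algebra Number Theory} 12 (2018), 493--549.

\bibitem[Bog80]{Bog80} F.~A.~Bogomolov. Points of finite order on an abelian variety. \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 44 (1980), 782--804.

\bibitem[BM17]{BM17} W.~D.~Brownawell and D.~W.~Masser. Zero estimates with moving targets. \emph{J. Lond. Math. Soc.} 95 (2017), 441--454.

\bibitem[Gal21]{Gal21} F.~Gallinaro. Solving systems of equations of raising-to-powers type. arXiv:2103.15675.

\bibitem[Gal22]{Gal22} F.~Gallinaro. \emph{Around Exponential-Algebraic Closedness}. PhD thesis, University of Leeds, 2022.

\bibitem[Gal23]{Gal23} F.~Gallinaro. Exponential sums equations and tropical geometry. \emph{Selecta Math.} 29 (2023). arXiv:2203.13767.

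\bibitem[GJ24]{GJ24} H.~Gluesing-Luerssen and B.~Jany. Decompositions of $q$-matroids using cyclic flats. \emph{SIAM J. Discrete Math.} 38 (2024).

\bibitem[Kir19]{Kir19} J.~Kirby. Blurred complex exponentiation. \emph{Selecta Math.} 25 (2019).

\bibitem[Lan75]{Lan75} S.~G.~Langton. Valuative criteria for families of vector bundles on algebraic varieties. \emph{Ann. of Math.} 101 (1975), 88--110.

\bibitem[MM24]{MM24} V.~Mantova and D.~Masser. Polynomial-exponential equations -- some new cases of solvability. \emph{Proc. Lond. Math. Soc.} 129 (2024). arXiv:2303.05592.

\bibitem[Mur95]{Mur95} K.~Murota. Computing the degree of determinants via combinatorial relaxation. \emph{SIAM J. Comput.} 24 (1995), 765--796.

\bibitem[MN15]{MN15} M.~Musta\c{t}\u{a} and J.~Nicaise. Weight functions on non-Archimedean analytic spaces and the Kontsevich--Soibelman skeleton. \emph{Algebr. Geom.} 2 (2015), 365--404.

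\bibitem[Nog17]{Nog17} J.~Noguchi. An application of the value distribution theory for semi-abelian varieties to problems of Ax--Lindemann and Manin--Mumford types. arXiv:1709.05779.

\bibitem[Pil95]{Pil95} J.~Pila. Density of integral and rational points on varieties. \emph{Ast\'erisque} 228 (1995), 183--187.

\bibitem[Pil11]{Pil11} J.~Pila. O-minimality and the Andr\'e--Oort conjecture for $\C^n$. \emph{Ann. of Math.} 173 (2011), 1779--1840.

\bibitem[PW06]{PW06} J.~Pila and A.~J.~Wilkie. The rational points of a definable set. \emph{Duke Math. J.} 133 (2006), 591--616.

\bibitem[Yam04]{Yam04} K.~Yamanoi. Holomorphic curves in abelian varieties and intersections with higher codimensional subvarieties. \emph{Forum Math.} 16 (2004), 749--788.

\bibitem[YC04]{YC04} Y.~Yomdin and G.~Comte. \emph{Tame Geometry with Application in Smooth Analysis}. Lecture Notes in Mathematics 1834, Springer, 2004.

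\bibitem[Zil05]{Zil05} B.~Zilber. Pseudo-exponentiation on algebraically closed fields of characteristic zero. \emph{Ann. Pure Appl. Logic} 132 (2005), 67--95.

\end{thebibliography}

\end{document}
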